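# Infinitely many positive solutions of the critical fractional $p$-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Positive entire solutions of the critical Sobolev equation are unique up to translations and dilations for the Laplacian, the $p$-Laplacian and the fractional Laplacian. We show that this fails for the fractional $p$-Laplacian. For every dimension $n$, every fixed value of $sp\in(0,n)$ and all large $p$, there are infinitely many inequivalent positive radial solutions of finite energy, and a continuum of bounded ones of infinite energy. For the same parameters, the number of positive solutions of the Lane–Emden problem in a ball tends to infinity as the exponent increases to the critical one.

## 1. Introduction

Let $0<s<1<p$, $sp<n$ and $q=np/(n-sp)$. Put
$$[u]^p=\frac12\iint_{\mathbb R^{2n}}\frac{|u(X)-u(Y)|^p}{|X-Y|^{n+sp}}\,dX\,dY,\qquad \mathcal D=\{u\in L^q:[u]<\infty\},\qquad \mathcal S=\inf_{\mathcal D\setminus\{0\}}\frac{[u]^p}{\|u\|_q^p}.$$
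The operator $(-\Delta_p)^s$ is the derivative of $[u]^p/p$. We study weak solutions of
$$(-\Delta_p)^su=u^{q-1},\quad u>0\quad\text{in }\mathbb R^n,\tag{1.1}$$
$$(-\Delta_p)^su=u^{q-1-\tau},\quad u>0\quad\text{in }B_1,\qquad u=0\ \text{ outside }B_1.\tag{1.2}$$
Two solutions of (1.1) are *equivalent* if they are related by a translation and a dilation $u\mapsto\lambda^{n/q}u(\lambda\,\cdot)$.

**Known results.** A main purpose of proving radial symmetry for such equations is to classify their solutions.

- For the Laplacian, uniqueness for (1.2) is due to Gidas, Ni and Nirenberg [GNN]. Uniqueness for (1.1) up to equivalence is due to Caffarelli, Gidas and Spruck [CGS].
- For the $p$-Laplacian, finite-energy solutions of (1.1) were classified in [DMMS, V, Sc]. Zhang [Z] recently removed the energy assumption.
- For the fractional Laplacian, solutions of (1.1) were classified in [CLO, Li]. De Marchis, Ianni and Saldaña [DIS] recently proved uniqueness for (1.2) when $n\ge2$ and $\tau>0$ is small.
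- For the fractional $p$-Laplacian, Chen and Li [CL] developed moving planes for $C^{1,1}$ solutions. Biswas, Roy and Sen [BRS] proved symmetry of $C^1$ solutions in a ball for $p>2$. For $p<2$, weak solutions were treated by Ye and Zhang [YZ] and by Xu and Yang [XY]; the latter also cover finite-energy solutions of (1.1). Brasco, Mosconi and Squassina [BMS] found the exact decay of the Sobolev extremals and conjectured their form. See [MS] for a survey.

In the last case the classification problem has remained open. To my knowledge, no example of non-uniqueness for (1.1), or for (1.2) with small $\tau>0$, was known for any $(n,s,p)$. We show that the expected classification is false, even among radially decreasing functions.

**Theorem 1.** *Let $n\ge1$ and $0<\sigma<n$. There is $p_0=p_0(n,\sigma)$ such that the following holds for every $p\ge p_0$ and $s=\sigma/p$.*

*(a) For every $k\ge1$, equation (1.1) has at least $2^{k-1}$ bounded, radially nonincreasing solutions $u\in\mathcal D$ with*
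$$\Big|\mathcal S^{-n/\sigma}\int u^q-k\Big|\le k\delta_p .$$
*Here $\delta_p$ is independent of $k$ and tends to $0$ as $p\to\infty$. All these solutions, for all $k$, are pairwise inequivalent.*

*(b) Equation (1.1) has a continuum of pairwise inequivalent, radially nonincreasing solutions $u\in W^{s,p}_{\rm loc}\cap L^\infty$ with $u(X)\asymp(1+|X|)^{-(n-sp)/p}$. In particular, they do not belong to $L^q$.*

**Theorem 2.** *For the same $(n,s,p)$, the number of radially nonincreasing solutions of (1.2) in $\mathcal D$ tends to infinity as $\tau\downarrow0$.*

The number $p_0$ is not explicit. We do not decide uniqueness for moderate $p$, or uniqueness of the least-energy solution.

**The mechanism.** For large $p$, the energy mainly couples radii whose ratio is near $(n/\sigma)^{p/(n-\sigma)}$ on a logarithmic scale. A bubble therefore concentrates on a geometric sequence of shells. Two concentric bubbles attract each other much more strongly when their sequences are in phase. This creates energy wells in which the ratio of their scales is trapped. In contrast with bubble towers such as those in [ADQ], no perturbation of the equation is needed.

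The construction is a variational gluing in the spirit of Séré [Se] and Coti Zelati–Rabinowitz [CR]. It also uses concentration-compactness [Lio], convexity of the energy in $u^p$ [BF], and minimization in a cone of monotone functions, as in [ST].

## 2. The energy in logarithmic variables

Fix $n$ and $\sigma$, and let $p$ be large. Until Section 7, the constants $c,C>0$ depend only on $n$ and $\sigma$. Put
$$z=\frac\sigma n,\quad \beta=\frac z{1-z},\quad \varepsilon=q^{-1/2},\quad L=\frac{\log(1/z)}\varepsilon,\quad N=\lfloor q^{1/4}\rfloor,\quad \ell=q^{1/8}.$$
Then $q=(1+\beta)p$, $e^{-\varepsilon L}=z$, and $\log q\ll\ell\ll N\ll L$. We write $[a\pm b]=[a-b,a+b]$.

Let $\mathcal K$ be the cone of nonnegative, radially nonincreasing functions in $\mathcal D$. We regard them as functions of $x=\varepsilon n\log|X|\in\mathbb R$ and set
$$U=e^{\varepsilon x}u,\qquad \rho_u=U^p,\qquad m_u=U^q=\rho_u^{1+\beta}.$$
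The dilations act by translating $U$. From now on, "translating $u$" refers to this action.

For $h>0$ let $\zeta=e^{-\varepsilon h}$, and let $\phi(h)$ be the mean of $|e_1-e^{-h/(n\varepsilon)}\omega|^{-n-\sigma}$ over $\omega\in S^{n-1}$. By subharmonicity, $\phi$ is decreasing. Let $\mathbb E$ denote integration against the probability measure
$$\nu(dh)=H^{-1}\zeta^{zq}(1-\zeta)^p\phi(h)\,dh,$$
where $H$ is the normalizing constant. In polar coordinates, $\|u\|_q^q$ and $[u]^p$ are fixed multiples of
$$M(u)=\int m_u\,dx,\qquad E(u)=\int e_u\,dx,\qquad\text{where}\quad e_u(x)=\mathbb E\Big(\frac{U(x)-\zeta U(x+h)}{1-\zeta}\Big)^p.$$
A *pair* is $(x,y)$ with $y=x+h>x$. With $\Delta u=u(x)-u(y)$, we have
$$E(u)=\iint(\Delta u)^p\,dK,\qquad dK=H^{-1}e^{(x-zy)/\varepsilon}\phi(y-x)\,dx\,dy.\tag{2.1}$$

**Lemma 2.1.** *As $p\to\infty$, the density of $h-L$ converges locally uniformly to that of a centered Gaussian $G$ of variance $1/\beta$. Moreover $\nu(h<L/2)\le e^{-cq}$. For each $\Lambda$ and large $p$, $\mathbb E[(1-\zeta)^{-1}e^{\Lambda|h-L|}]\le C_\Lambda$.*

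*Proof.* Write $\zeta^{zq}(1-\zeta)^p=e^{q\varphi(\varepsilon h)}$, where $\varphi(t)=-zt+(1-z)\log(1-e^{-t})$. This function is strictly concave. Its maximum is at $t=\varepsilon L$, where $\varphi''=-\beta$. Hence
$$q\varphi(\varepsilon h)-q\varphi(\varepsilon L)\le-c\min(|h-L|^2,|h-L|/\varepsilon).$$
For $h\ge L/2$, $\phi\to1$ uniformly and $1-\zeta\ge c$. For $h<L/2$, we have $\phi\le(1-\zeta)^{-2n}$, and $\zeta^{zq}(1-\zeta)^{p-2n-1}$ is increasing in $h$. Laplace's method now gives all the claims. ∎

The integrand of $e_u(x)$ equals $\rho_u(x)\Gamma_h(g)^p$, where
$$g=\log\frac{\rho_u(x)}{\rho_u(x+h)},\qquad \Gamma_h(g)=\Big(1+\frac{\zeta}{1-\zeta}(1-e^{-g/p})\Big)_+ .$$
The function $\Gamma_h$ is nondecreasing, and
$$\Gamma_h(g)^p\le e^{g\zeta/(1-\zeta)};\qquad \Gamma_h(g)^pe^{-\beta g}\to1\ \text{ uniformly for }|h-L|\le R,\ |g|\le R\log q,\tag{2.2}$$
for each fixed $R$. The ratio $\zeta/(1-\zeta)$ is always at most $1/(\varepsilon h)$. For $h\ge L/2$ it is at most $\min(C,\beta+C\varepsilon|h-L|)$. Therefore
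$$g\le \Lambda\min(h,1+|h-L|)\quad\Longrightarrow\quad\Gamma_h(g)^p\le e^{C\Lambda(1+|h-L|)}.\tag{2.3}$$

**Tame functions.** Given $\Theta>0$, we write $\theta=e^{-\varepsilon x}\Theta^{1/p}$, so that $\rho_\theta=\Theta$. In the same way $F$ determines $f$. Call $\Theta$ *tame* if
$$|\log\Theta(x+h)-\log\Theta(x)|\le C\min(h,1+|h-L|).$$
Then $\theta$ is decreasing, and its energy integrand is at most $\Theta(y)e^{C(1+|h-L|)}$. So for every measurable set $Y$,
$$\iint_{y\in Y}(\Delta\theta)^p\,dK\le C\int_Y\Theta.\tag{2.4}$$

Put $\alpha=0.9\log(1/z)$. Fix $\gamma\in(0,1)$ so small that
$$z^{0.1}e^{\beta\gamma}\,\mathbf E\, e^{(1+\beta)\gamma|G|}<\mathbf E\, e^{-\beta\gamma|G|},\tag{2.5}$$
where $\mathbf E$ is the Gaussian expectation. Define
$$d(x)=\min_{i\in\mathbb Z}\big(\alpha i_++9\alpha i_-+\gamma|x-iL|\big),\qquad D_R=\{d\le R\}.$$
The function $d$ is subadditive and $\gamma$-Lipschitz, and $d(-x)\le9d(x)$. Also $e^{-d}$ is tame, $|D_R|\le CR^2$ for $R\ge1$, and
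$$d(x)\ge\max\{\alpha x/L,\ -9\alpha x/L,\ \gamma\operatorname{dist}(x,L\mathbb Z)\}.\tag{2.6}$$

**Maxima and minima.** Convexity of $t^p$ gives
$$E(\max(u,v))+E(\min(u,v))\le E(u)+E(v).\tag{2.7}$$
Call $[u(y),u(x)]$ the *range* of $u$ on a pair. The range of a maximum lies in the range of the function that is largest at $x$. The range of a minimum lies in that of the function that is smallest at $y$.

For $v=\min(\theta,\max(u,f))$, with $\theta$ and $f$ decreasing, each pair has one of three types:

- **(P1)** $\theta(y)\le\max(u,f)(y)$, and the range of $v$ lies in that of $\theta$.
- **(P2)** $\theta(y)>f(y)$, and the range of $v$ lies in that of $f$.
- **(P3)** $\theta(x)>f(x)$, and the range of $v$ lies in that of $u$.

Indeed, if $\theta(y)>\max(u,f)(y)$, then (P2) holds when $v(x)\le f(x)$, and (P3) holds otherwise.

**Basic inequalities.** By convexity,
$$\rho_u(x)\le(1-\zeta)\Big(\frac{U(x)-\zeta U(x+h)}{1-\zeta}\Big)^p+\zeta\rho_u(x+h).\tag{2.8}$$
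Integrating in $x$, first for bounded truncations of $u$ with compact support, gives the Hardy inequality $\int\rho_u\le E(u)$ of [FS]. Monotonicity of $u$ gives
$$\rho_u(x)\le\frac C\varepsilon\int_{x-1}^x\rho_u,\qquad m_u(x)\le\frac C\varepsilon\int_{x-1}^xm_u.\tag{2.9}$$

**Lemma 2.2.** *Suppose $\rho_u\le q$, and let $\eta(t)=q^{-1}+\int_{t-1}^{t+1}\rho_u$. If $|t-x-L|\le R$, then for large $p$*
$$m_u(x)\le C_R\,\eta(t)^\beta e_u(x)+q^{-\beta}\rho_u(x).$$

*Proof.* We may assume $\rho_u(x)\ge1/q$. We have $\rho_u\le\eta(t)$ on a subset of $[t\pm1]$ of measure at least $1$. Lemma 2.1 and (2.2) give $e_u(x)\ge c_R\,\rho_u(x)(\rho_u(x)/\eta(t))^\beta$. ∎

Let $S=\inf_{\mathcal K\setminus\{0\}}E/M^{1-z}$. If $E(u)=1$, then Hardy's inequality, (2.9) and Lemma 2.2 give $M(u)\le C$. Testing with $\rho_u=e^{-d}$ bounds $S$ from above. Thus $c\le S\le C$. Set
$$\mathcal E=E/S,\qquad I=(1+\beta)\mathcal E-M,\qquad M(u;J)=\int_Jm_u,\qquad\mathcal E(u;J)=S^{-1}\int_Je_u.$$
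The functionals $\mathcal E$, $M$, $I$ extend to $\mathcal D$. Symmetric decreasing rearrangement does not increase $[u]$ (see [AL, FS]). So the Sobolev inequality reads $\mathcal E\ge M^{1-z}$ on all of $\mathcal D$.

## 3. Almost extremal functions

In what follows, $o(1)$ denotes a quantity bounded by a function of $(\delta,p)$ alone that tends to $0$ as $(\delta,p)\to(0,\infty)$. We write $o_p(1)$ if the bound depends on $p$ alone. The parameter $\delta$ is always below a small constant.

**Proposition 3.1.** *There are constants $c_0,R_0>0$ with the following property. If $u\in\mathcal K$, $|M(u)-1|\le\delta$ and $\mathcal E(u)\le1+\delta$, then there is a point $\xi$, called a head of $u$, such that*
$$M(u;[\xi\pm R_0])\ge c_0,\qquad M(u;(-\infty,\xi-\ell))+\int_{d(x-\xi)>\ell/2}(m_u+\rho_u)=o(1).$$

*Proof.* Normalize $M(u)=1$. It suffices to take a sequence with $p\to\infty$ and $\mathcal E(u)\to1$, and to prove the claim along a subsequence with $c_0,R_0$ independent of the sequence. We pass to subsequences freely. Note that $\int\rho_u\le C$ and $\rho_u\le q$.

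*Step 1: a local Sobolev inequality.* For any sequence of centers $\xi$, put
$$\mu=\lim_{R\to\infty}\lim M(u;\xi+D_R),\qquad\lambda=\lim_{R\to\infty}\lim\mathcal E(u;\xi+D_R).$$
We claim that $\mu^{1-z}\le\lambda$. Take $\xi=0$, fix $R\ge1$, and set
$$\Theta=e^{2R-d},\quad\Theta^+=q^{(1-(d-R)_+)_+}\Theta,\quad F=e^{-R},\quad v=\min(\theta^+,\max(u,f)).$$
The function $\log\Theta^+$ is $C\log q$-Lipschitz, so $\theta^+$ is decreasing. Also $v\ge u$ on $D_R$. We estimate $E(v)$ by types.

Pairs of type (P3) contribute at most $\int_{D_{3R}}e_u$. Pairs of type (P2) contribute at most $CR^2e^{-R}$. For type (P1) we have $y\notin D_R$ and $v(y)\ge\theta(y)$. By (2.4), those with $v(x)\le\theta(x)$ contribute at most
$$C\int_{D_{3R}\setminus D_R}\rho_u+CR^2e^{-R}.$$

The remaining pairs have $x\in D_{R+1}$ and $\theta(x)<v(x)\le u(x)$. For $h<L/2$, comparison with $\theta^+$ bounds their contribution by $C_R\,q\exp(C\varepsilon^{-1}\log q-cq)$, which tends to $0$. For $h\ge L/2$, use $\Delta v\le u(x)-\theta(y)$ and (2.2) with $g\le\log(\rho_u(x)/\Theta(x))+d(h)$. The integrand is at most $m_u(x)\Theta(x)^{-\beta}e^{C(1+|h-L|)}$, so these pairs contribute at most $Ce^{-\beta R}$.

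Now apply the Sobolev inequality to $v$, pass to the limit, and let $R\to\infty$. The term $\lim\int_{D_{3R}\setminus D_R}\rho_u$ tends to $0$, because $\lim\int_{D_R}\rho_u$ is bounded and monotone in $R$. This proves the claim.

*Step 2: tightness.* Let $\eta>0$. The set of $t$ with $\int_{t-1}^{t+1}\rho_u>\eta$ is covered by at most $C/\eta$ intervals of length $4$. Group their centers into clusters, so that $d$-distances stay bounded within a cluster and diverge between clusters. Let $\mu_i$ be the masses that Step 1 attaches to the clusters.

Lemma 2.2 gives $\sum\mu_i\ge1-C\eta^\beta$, and Step 1 gives $\sum\mu_i^{1-z}\le1$. Hence $\max\mu_i^z\ge1-C\eta^\beta$. For small $\eta$ the dominant cluster does not depend on $\eta$. So there are centers $\xi$ with $\mu=1$, and therefore $\lambda=1$.

Let $\pi=\lim_R\limsup\int_{d(x-\xi)>R}\rho_u$. By (2.8), $\rho_u\le e_u+\mathbb E[\zeta\rho_u(\cdot+h)]$. With Lemma 2.1 this gives $\pi\le z\pi$, so $\pi=0$. Thus $m_u+\rho_u$ is tight with respect to $d(\cdot-\xi)$.

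This holds along a subsequence of every sequence. Arguing by contradiction, for each $\eta$ there is therefore an $R$, independent of the sequence, such that eventually $\int_{d(x-\xi)>R}(m_u+\rho_u)\le\eta$ for some $\xi$. Take $\eta$ to be a small constant and translate so that $\xi=0$. Tightness persists, and Lemma 2.2 gives a constant $R_*$ with
$$m_u\le e_u/(2S)+q^{-\beta}\rho_u\quad\text{outside }D:=D_{R_*}.\tag{3.1}$$
The set $D$ lies in boundedly many of the intervals $[iL\pm R_0]$, where $R_0=R_*/\gamma$.

*Step 3: the first shell has definite mass.* Given $y$, choose $y'\in[y-1,y]$ with $e_u(y')\le C$, and let $J=(-\infty,y')$. By (2.1) and the monotonicity of $\phi$,
$$E(\min(u,u(y')))\le\int_{y'}^\infty e_u+\varepsilon e_u(y').$$
The Sobolev inequality gives $\mathcal E(u;J^c)\ge M(u;J^c)-o(1)$. Together with (3.1), this yields
$$\mathcal E(u;J)\le M(u;J)+o(1),\qquad M(u;J\setminus D)\le M(u;J\cap D)+o(1).\tag{3.2}$$

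Let $a_i=\lim M(u;[iL\pm L/2])$. By tightness $\sum a_i=1$, and by (3.2) $a_i=0$ for very negative $i$. Let $i$ be the least index with $a_i>0$, and put $\xi=iL$. Taking $y=\xi+L/2$ in (3.2) gives
$$M(u;[\xi\pm R_0])\ge a_i/2-o(1),\qquad\mathcal E(u;[\xi\pm R_0])\le a_i+o(1).$$
Integrate Lemma 2.2 over $[\xi\pm R_0]$ with $t=\xi+L-R_0-2$, and divide by $a_i$. We get $\liminf\eta(t)\ge c$. By Hölder's inequality, $M(u;[t\pm1])\ge c'$ eventually, with $c'$ independent of the sequence. The interval $[t\pm1]$ misses $D$, so (3.2) with $y=\xi+L-R_0$ gives $a_i\ge c'$.

Take $c_0=c'/4$. The second assertion follows from tightness and the minimality of $i$. ∎

## 4. Towers

Fix $k\ge1$ and a *pattern* $N_1,\dots,N_{k-1}\in\{N,N+1\}$. All estimates in Sections 4 and 5 are uniform in $k$ and in the pattern.

A *configuration* is a vector $\mathbf x=(x_1,\dots,x_k)$ whose *offsets* $|x_{j+1}-x_j-N_jL|$ are at most $L$. It is *aligned* if they are at most $L/8$. Its *windows* are $W_j=(y_{j-1},y_j)$, where $y_j=(x_j+x_{j+1})/2$, $y_0=-\infty$ and $y_k=\infty$. Put $C_j=[x_j\pm NL/4]$ and $C_j'=[x_j\pm NL/8]$.

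We say that the value $e^{-\varepsilon t}$ has *level* $t$. For an interval $J$ with endpoints $a<b$, define the *layer* $u_J$ and its share of the energy by
$$u_J=\big(\min(u,e^{-\varepsilon a})-e^{-\varepsilon b}\big)_+,\qquad A(u;J)=S^{-1}\iint(\Delta u)^{p-1}\Delta u_J\,dK.$$
Then $A(u;\cdot)$ is a measure of total mass $\mathcal E(u)$, and $A(u;J)\ge\mathcal E(u_J)$. Its integrand is monotone under inclusion of ranges. Write
$$u_j=u_{W_j},\qquad A_j=A(u;W_j),\qquad B_j=\int m_u\,\frac{u_j}u.$$
Thus $u=\sum u_j$ and $\langle I'(u),u_j\rangle=q(A_j-B_j)$.

**Definition.** A function $u\in\mathcal K$ is a *$\delta$-tower* over $\mathbf x$ with masses $\mu\in Q=[\frac12,\frac32]^k$ if for all $j$
$$\begin{aligned}&A_j\le\mu_j^{1-z}+\delta,&&M(u;W_j)\le\mu_j+\delta,\\&M(u;[x_j-\tfrac L{10},x_j+\tfrac{NL}8])\ge\mu_j-\delta,\qquad&&M(u;[x_j\pm\tfrac L{10}])\ge c_0\mu_j-\delta.\end{aligned}\tag{4.1}$$
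If no masses are mentioned, $\mu=\mathbf 1$. The tower is *balanced* if $A_j=B_j$ for all $j$; then $I(u)=\beta\sum B_j$. A function is *confined* over $\mathbf x$ if
$$\rho_u(x)\le\exp\big(2\ell-\alpha\operatorname{dist}(x,\{x_1,\dots,x_k\})/L\big).$$

A *$\delta$-family* assigns to each $\mu\in Q$ a $\delta$-tower with masses $\mu$ over one fixed configuration, with $A_j$ and $B_j$ continuous in $\mu$. For every family below, this continuity follows from dominated convergence.

**Lemma 4.1.** *Let $u$ be a $\delta$-tower with masses $\mu$.*

*(a) We have $m_u,\rho_u\le C/\varepsilon$ and $\|m_{u_j}-m_u1_{W_j}\|_1=o(1)$. Both $M(u_j)$ and $B_j$ equal $\mu_j+o(1)$. Each of $\mathcal E(u_j)$, $A(u;C_j)$ and $A_j$ equals $\mu_j^{1-z}+o(1)$.*

*(b) The heads $\xi_j$ of $\mu_j^{-1/q}u_j$ satisfy $|\xi_j-x_j|\le L/9$. If $\mathbf x$ is aligned, then $\boldsymbol\xi$ has offsets less than $L/2$, and $u$ is an $o(1)$-tower over $\boldsymbol\xi$ with masses $\mu$.*

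*Proof.* The pointwise bounds follow from (2.9). In particular $U<e^\varepsilon$. On $C_j'$, passing from $u$ to $u_{C_j}$ or $u_j$ therefore lowers $U$ by at most $z^{N/8}$. It lowers $m_u$ and $\rho_u$ there by at most $q^2z^{N/8}$.

Hence $M(u_{C_j};C_j')\ge\mu_j-o(1)$, and the Sobolev inequality gives $\mathcal E(u_{C_j})\ge\mu_j^{1-z}-o(1)$. Both $\mathcal E(u_j)$ and $A(u;C_j)$ lie between $\mathcal E(u_{C_j})$ and $A_j$.

Next, $m_{u_j}\le m_uu_j/u\le\min(m_u,qe^{\varepsilon(x-y_{j-1})})$, and $u_j=0$ for $x>y_j+1$. So
$$B_j\le M(u;[y_{j-1}-NL/8,\ y_j+1])+o_p(1)\le\mu_j+o(1).$$
This proves (a).

By (a), the measures $A(u;\cdot)$ and $M(u;\cdot)$ give mass $o(1)$ to each component of $\mathbb R\setminus\bigcup C_j$. Part (b) follows from this and a comparison of Proposition 3.1 with (4.1). ∎

For the same reason, moving each $y_j$ by at most $L$ affects Lemmas 4.1(a) and 4.2(a) only through the $o(1)$ terms.

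**Lemma 4.2.** *Let $u$ be a $\delta$-tower, and put $T_\mu u=\sum\mu_j^{1/q}u_j$.*

*(a) $T_\mu u$ is an $o(1)$-family. Moreover $\rho_u/2\le\rho_{T_\mu u}\le2\rho_u$ and $\|m_{T_\mu u}-\mu_jm_u\|_{L^1(W_j)}=o(1)$.*

*(b) If $u$ is balanced, then*
$$I(T_\mu u)\le(1+\beta)\sum\mu_j^{1-z}A_j-M(T_\mu u)\le I(u)-c|\mu-\mathbf 1|^2.$$

*(c) Every $\delta$-family contains a balanced $o(1)$-tower.*

*Proof.* Put $t_j=\mu_j^{1/q}=1+O(1/q)$, $\lambda_j=\Delta u_j/\Delta u$ and $\vartheta_j=u_j/u$. The $\lambda_j$ and the $\vartheta_j$ are partitions of unity, and
$$S^{-1}\!\iint\lambda_j(1-\lambda_j)(\Delta u)^pdK\le A_j-\mathcal E(u_j)=o(1),\qquad\int\vartheta_j(1-\vartheta_j)m_u\le B_j-M(u_j)=o(1).\tag{4.2}$$

(a) We have
$$\Big(\sum t_i\vartheta_i\Big)^q=\mu_j+O(1-\vartheta_j),\qquad t_j\Big(\sum t_i\lambda_i\Big)^{p-1}=\mu_j^{1-z}+O(1-\lambda_j).$$
Also, $T_\mu$ moves levels by $O(\varepsilon)$, and $A(u;[y_j\pm1])=o(1)$. The claims follow from (4.2) and Lemma 4.1.

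(b) The first inequality is Jensen's. By Taylor's formula,
$$\sum\vartheta_jt_j^q-\Big(\sum\vartheta_jt_j\Big)^q\le Cq^2\sum_{i,j}\vartheta_i\vartheta_j(t_i-t_j)^2\le C\sum\vartheta_j(1-\vartheta_j)(\mu_j-1)^2.$$
So $M(T_\mu u)\ge\sum\mu_jB_j-o(1)|\mu-\mathbf 1|^2$. Now use $A_j=B_j$ and $(1+\beta)t^{1-z}-t\le\beta-c(t-1)^2$ on $[\frac12,\frac32]$.

(c) Along the family, $A_j-B_j=\mu_j^{1-z}-\mu_j+o(1)$. This is positive for $\mu_j=\frac12$ and negative for $\mu_j=\frac32$. The Poincaré–Miranda theorem gives a common zero, and there $\mu_j=1+o(1)$ for all $j$. ∎

A *block* $P$ is a set of consecutive indices, and $\mathbf x_P$ is the corresponding configuration. For $v$ confined over $\mathbf x_P$, its *trimming* is $\bar v=v_{J_P}$, where $J_P$ is the $5NL$-neighborhood of the convex hull of $\mathbf x_P$.

Within $3NL$ of the hull, trimming lowers $\rho_v$ and $m_v$ by at most $e^{C\ell}e^{-\varepsilon(\max J_P-x)}\le e^{C\ell}z^{2N}$. Elsewhere, confinement bounds the total mass by $z^{2N}$. Hence
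$$\mathcal E(\bar v)\le\mathcal E(v),\qquad0\le M(v)-M(\bar v)\le z^{1.9N}.\tag{4.3}$$

**Lemma 4.3 (gluing).** *Divide the indices into consecutive blocks $P_1,\dots,P_r$. Let $v^i$ be a confined $\delta$-tower over $\mathbf x_{P_i}$, with any masses. Then $w=\max_i\bar v^i$ is a confined $o(1)$-tower over $\mathbf x$ with the same masses. If $t_i$ lies within $2NL$ of both $\mathbf x_{P_i}$ and $\mathbf x_{P_{i+1}}$, then*
$$I(w)\le\sum_i I(v^i)+rz^{1.5N}-c\varepsilon\sum_{i<r}\min(\rho_{v^i},\rho_{v^{i+1}})(t_i).$$

*Proof.* Let $w_i=\max(\bar v^1,\dots,\bar v^i)$ and $g=\min(w_i,\bar v^{i+1})$. By (2.7),
$$I(w_{i+1})\le I(w_i)+I(\bar v^{i+1})-I(g).$$
Confinement gives $\sup\rho_g=o_p(1)$. So Hardy's inequality and (2.9) give $I(g)\ge c\int\rho_g\ge c\varepsilon\rho_g(t_i)$. Together with the trimming estimates, this proves the inequality.

The three mass conditions in (4.1) follow from (4.3) and confinement. It remains to bound $A(w;W_j)$. Consider the pairs that contribute to it.

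First take those for which $w(x)$ has level at least $y_{j-2}$; for $j\le2$, take all of them. If $j>2$, the last condition in (4.1) at the index $j-2$ forces $x\ge x_{j-2}-L$. A block attaining the maximum at $x$ satisfies $\min J_{P_i}<y_j$ and $\max J_{P_i}\ge x-1$. So only boundedly many blocks occur. By Lemma 4.1(a), the block containing $j$ contributes at most $\mu_j^{1-z}+o(1)$, and each of the others contributes $o(1)$.

For the remaining pairs, the range of $w$ contains all the levels in $W_{j-1}$. They contribute at most $z^{N/2}A(w;W_{j-1})$. Induction on $j$ finishes the proof. ∎

## 5. Repairing a tower

**Proposition 5.1.** *There are a constant $\delta_0>0$ and numbers $\delta_p\to0$ such that the following holds for large $p$. Let $\mathcal N$ be the set of balanced $\delta_0$-towers over aligned configurations. Then $\mathcal N\neq\emptyset$. For each $u\in\mathcal N$ there is a confined, balanced $\delta_p$-tower $u'$ over an aligned configuration with either $I(u')<I(u)$ or $u'=u$.*

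*Proof.* Let $\xi_j$ be the heads of $u$, and put $\Theta_j=e^{\ell-d(\cdot-\xi_j)}$. Each of the following three steps either leaves the function unchanged or strictly lowers $I$.

**Step 1: truncation.** Fix an integer $n_0\ge10\alpha/\gamma$, and let
$$\psi(x)=\frac1{n_0}\sum_{i=0}^{n_0-1}\log\max_j\Theta_j(x+iL),\qquad\Theta=e^\psi.$$
Then $\Theta$ is tame, $\Theta\asymp\max\Theta_j$, and $\psi$ is $\gamma$-Lipschitz. The numbers $g_+=\psi(x)-\psi(x+L)$ and $g_-=\psi(x-L)-\psi(x)$ lie in $[-9\alpha,\alpha]$ and differ by at most $\gamma$.

Let $v=T_\mu u$, which is an $o(1)$-family over $\boldsymbol\xi$. Put $Y=\{\rho_v>\Theta\}$. Since $\rho_v\le q$, every $x\in Y$ has $d(x-\xi_j)\ge\ell-C\log q$ for all $j$. Proposition 3.1 and Lemma 4.1 give
$$\eta:=q^{-1}+\sup_{x\in Y}\int_{[x+L\pm1]}\rho_v=o(1),\qquad\int_{Y\cap W_j}\Theta=o(1).\tag{5.1}$$
The first estimate uses Hölder's inequality. For the second, use $\Theta\le2\rho_{u_j}+2q^2z^{N/8}$ on $Y\cap C_j'$, and (2.6) on $W_j\setminus C_j'$.

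We claim that
$$I(\min(v,\theta))\le I(v)-c\int(\rho_v-\Theta)_+.\tag{5.2}$$
For $i\ge0$ let $v^i=\min(v,2^{i/p}\theta)$, $\rho^i=\rho_{v^i}$ and $w=\rho^{i+1}-\rho^i$. The function $(r,r')\mapsto(r^{1/p}-\zeta r'^{1/p})_+^p$ is convex. Its tangent inequality gives
$$E(v^{i+1})-E(v^i)\ge\int w\,(\mathcal A-\mathcal B),$$
where
$$\mathcal A(x)=\mathbb E\,a_h\Big(\log\frac{\rho^i(x)}{\rho^i(x+h)}\Big),\qquad\mathcal B(x)=\mathbb E\,b_h\Big(\log\frac{\rho^i(x-h)}{\rho^i(x)}\Big).$$
Here $a_h(g)=\Gamma_h(g)^{p-1}/(1-\zeta)$ and $b_h(g)=\zeta e^{g(p-1)/p}a_h(g)$. Both are nondecreasing in $g$.

Suppose $w(x)>0$. Then $x\in Y$, and $\rho^i\le2^i\Theta$ with equality at $x$. So the argument of $a_h$ is at least $g_+-\gamma|h-L|$, and the argument of $b_h$ is at most $\min(\gamma h,g_-+\gamma|h-L|)$. By Lemma 2.1, (2.2) and (2.3),
$$(1-z)\mathcal A\ge e^{\beta g_+}\mathbf E\,e^{-\beta\gamma|G|}-o_p(1),\qquad(1-z)\mathcal B\le ze^{(1+\beta)g_-}\mathbf E\,e^{(1+\beta)\gamma|G|}+o_p(1).$$
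Since $ze^\alpha=z^{0.1}$, condition (2.5) gives $\mathcal A\ge c$ and $\mathcal B\le(1-c)\mathcal A$.

We also have $\mathcal A(x)\ge c(\rho^i(x)/\eta)^\beta$. If $\rho^i(x)\ge\eta$, this follows as in Lemma 2.2; otherwise it follows from $\mathcal A\ge c$. Therefore
$$M(v^{i+1})-M(v^i)\le(1+\beta)\int w\,(2\rho^i)^\beta\le C\eta^\beta\int w\mathcal A,$$
and so $I(v^{i+1})-I(v^i)\ge c\int w$. The same tangent inequality with $\rho_v-\rho^i$ in place of $w$ gives $E(v^i)\le E(v)$. Also $M(v^i)\to M(v)$. Summing over $i$ proves (5.2).

Next we check that $\min(v,\theta)$ is an $o(1)$-family over $\boldsymbol\xi$. The mass removed from each window is $o(1)$. On pairs with $y\notin Y$, the range of $\min(v,\theta)$ lies in that of $v$. On the other pairs it lies in that of $\theta$.

Near the points $y_j$ we have $|\log\Theta|\le CL$. So the range of $\theta$ meets the levels $W_j$ only if $y\in[y_{j-1}-C,y_j+C+h]$. This interval meets at most $C(1+h/L)$ windows. By (5.1) and Lemma 2.1, these pairs add $o(1)$ to $A_j$.

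Lemma 4.2(b),(c) and (5.2) now give a balanced $o(1)$-tower over $\boldsymbol\xi$ that either equals $u$ or has smaller $I$. Rename it $u$. It satisfies
$$\rho_u\le C\max_j\Theta_j,\tag{5.3}$$
and $m_u$ has changed by $o(1)$ in each $L^1(W_j)$. From now on, windows refer to $\boldsymbol\xi$.

*A model bubble.* By the definition of $S$, there is a function in $\mathcal K$ with $\mathcal E=M\in[1,1+q^{-2}]$ and head $0$. Apply Step 1 to it with $k=1$. We obtain a balanced $o_p(1)$-tower $\omega$ over $\{0\}$ with
$$\rho_\omega\le Ce^{\ell-d},\qquad \max_{t>0}I(t\omega)=I(\omega)\le\beta(1+q^{-2}).$$
Glue translates of the functions $\mu_j^{1/q}\omega$ with zero offsets, and apply Lemma 4.2(c). This shows that $\mathcal N\neq\emptyset$.

**Step 2: replacing poor bubbles.** By (5.3), the mass in $W_j\setminus C_j'$ is $o_p(1)$. The proof of Lemma 4.1 therefore gives
$$\|m_{u_j}-m_u1_{W_j}\|_1=o_p(1),\qquad B_j=M(u_j)+o_p(1).$$
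Since $B_j=A_j\ge M(u_j)^{1-z}$, we get $B_j\ge1-o_p(1)$. Call $j$ *good* if $B_j\le1+1/q$, and *bad* otherwise.

For good $j$, Proposition 3.1 applies to $u_j$ with errors $o_p(1)$. The resulting head is within $2\ell$ of $\xi_j$, because $m_u$ changed only by $o(1)$ in Step 1. So (4.1), Lemma 4.1(a) and (4.2) hold at good indices with errors $o_p(1)$. If all indices are good, keep $u$.

Otherwise let $b\ge1$ be the number of bad indices. For each maximal block $P$ of good indices, put $v^P=\sum_{j\in P}\mu_j^{1/q}u_j$. This is a confined $o_p(1)$-family over $\boldsymbol\xi_P$. Indeed, the upper bounds in the proof of Lemma 4.2(a) persist when $t_i=0$ for $i\notin P$, and the lower bounds follow from $v^P\ge t_ju_j$. By Jensen's inequality, $\mathcal E(v^P)\le\sum_{j\in P}\mu_j^{1-z}A_j$.

Let $\mu'$ equal $\mu$ at good indices and $1$ at bad ones. The functions $v^P$ and the bad $u_j$ are the layers of $v=T_{\mu'}u$ obtained from at most $2b$ cuts. Each cut value $a$ has level $y_j+O(1)$ for some $j$, and the mass lost through that cut is at most
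$$\int_{v>a}m_v\min(1,qa/v)\le q^{-2}.$$
To see the last bound, note that the integrand is at most $Cq^2e^{\varepsilon(x-y_j)}$ for $x<y_j-NL/8$, and use (5.3) on the rest. Lemma 4.2(b) now gives
$$\sum_PI(v^P)\le I(u)-\beta\sum_{j\text{ bad}}B_j+2bq^{-2}.$$

At each bad index, insert $\mu_j^{1/q}\omega$ translated to $\xi_j$. Glue the resulting blocks, of which there are at most $3b$. We get an $o_p(1)$-family on which
$$I\le I(u)-b(\beta/q-Cq^{-2})<I(u).$$
Lemma 4.2(c) gives a balanced $o_p(1)$-tower over $\boldsymbol\xi$ that satisfies (5.3). Rename it $u$.

**Step 3: restoring the phases.** If $\boldsymbol\xi$ is aligned, we are done. Otherwise cut the index set at every offset larger than $L/8$. This gives $r\ge2$ blocks. Put $v=T_\mu u$ and, with $C$ as in (5.3),
$$\Theta^P=3C\max_{j\in P}\Theta_j,\qquad F^P=\min\Big(\Theta^P,\max_{P'\ne P}\Theta^{P'}\Big),\qquad v^P=\min(\theta^P,\max(v,f^P)).$$

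*Separating the blocks is cheap.* We claim that
$$\int F^P\le z^{1.5N}.\tag{5.4}$$
For $i<j$, (2.6) gives
$$\int\min(\Theta_i,\Theta_j)\le CLe^{\ell}e^{-0.9\alpha(\xi_j-\xi_i)/L}\le CLe^\ell z^{0.81(N-1)(j-i)}.$$
For each $a$, at most $2a$ pairs with $j-i=a$ have exactly one index in $P$. So those with $a\ge2$ contribute at most $CLe^\ell z^{1.62N}$ in total. For adjacent indices across a cut, $\operatorname{dist}(\xi_{j+1}-\xi_j,L\mathbb Z)>L/8$. Then (2.6) gives $\int\min(\Theta_j,\Theta_{j+1})\le e^{-cL}$. Since $L\gg N$, (5.4) follows.

The sets $Z_P=\{\Theta^P>F^P\}$ are disjoint, and $\rho_v<\Theta^P$ on $Z_P$. Pairs of type (P1) for $v^P$ therefore have $\Theta^P(y)=F^P(y)$. By (2.4) and (5.4), types (P1) and (P2) contribute at most $Cz^{1.5N}$. Type (P3) requires $x\in Z_P$. Since $\max_Pv^P\ge v$, we conclude, using (4.3), that
$$\sum_PI(\bar v^P)\le I(v)+Crz^{1.5N}\le I(u)+Crz^{1.5N}.\tag{5.5}$$

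Each $\bar v^P$ is a confined $o_p(1)$-family over $\boldsymbol\xi_P$, as we now check. For $j\in P$, the barriers of the other blocks are negligible on $W_j$, so $\|m_{v^P}-m_v\|_{L^1(W_j)}=o_p(1)$. As in Lemma 4.1, this gives $A(v^P;W_j)\ge\mu_j^{1-z}-o_p(1)$. On the other hand, the classification of pairs gives, for $P'\ne P$,
$$A(v^P;W_j)+A(v^{P'};W_j)\le A(v;W_j)+o_p(1)\le\mu_j^{1-z}+o_p(1).$$
So each block puts energy $o_p(1)$ into each window of another block. After trimming, only boundedly many such windows are involved.

*Rejoining them in phase gains more.* Let $P,P'$ be consecutive blocks, and let $j$ be the last index of $P$. Put
$$x_*=\xi_j+N_jL,\qquad J_*=[x_*\pm3L/4],\qquad\eta_*=z^{1.2N}.$$
Note that $\rho_{v^P}$ is always within a factor $2$ of its value at $\mu=\mathbf 1$.

*Case 1: at $\mu=\mathbf 1$, $\rho_{v^P}(t)\ge\eta_*$ for some $t\in J_*$.* Then $\Theta^P(t)\ge\eta_*$, and (2.6) forces $|t-x_*|\le CN$. By (4.1), there is $t'\in[\xi_{j+1}\pm L/10]$ with $\rho_{v^{P'}}(t')\ge\eta_*$ at $\mu=\mathbf 1$. Translate $P'$ relative to $P$ so that $t'$ moves to $t$. The new offset is at most $L/8$. In Lemma 4.3, this junction gains at least $c\varepsilon\eta_*$ for every $\mu$.

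*Case 2: there is no such $t$.* Then $\rho_{\bar v^P}\le2\eta_*$ on $J_*$ for all $\mu$. Let
$$\kappa=q^{-1}e^{-\varepsilon x_*},\qquad F=C_1\eta_*e^{-\alpha|x-x_*|/L},\qquad\tilde v=\max(\bar v^P+\kappa1_{x<x_*},f).$$
On $J_*$ we have $\kappa e^{\varepsilon x}\le1/(qz)$. So $\bar v^P+\kappa\le f$ there, for a suitable constant $C_1$. Thus $\tilde v=f$ on $J_*$, and $\tilde v$ is nonincreasing.

The function $\tilde v$ is confined. Indeed, $\Xi=Ce^{\ell-\alpha\operatorname{dist}(\cdot,\boldsymbol\xi_P)/L}$ dominates $\rho_{\bar v^P}$ and $F$, and $\kappa e^{\varepsilon x}\le2q^{-1}\Xi^{1/p}$ for $x<x_*$. Hence $\rho_{\tilde v}\le e^2\Xi$.

Unless a pair jumps over all of $J_*$, the range of $\tilde v$ lies in that of $\bar v^P$, $\bar v^P+\kappa$ or $f$. A pair that jumps over $J_*$ has
$$h\ge3L/2,\qquad \rho_{\tilde v}(x)\le e^{2\ell},\qquad \rho_{\tilde v}(y)\ge\eta_*e^{-\alpha h/L}.$$
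By (2.3) and Lemma 2.1, all such pairs contribute at most
$$e^{2\ell}\,\mathbb E\big[h\,e^{C(1+|h-L|)}1_{h\ge3L/2}\big]\le e^{-L}.$$
Hence $\mathcal E(\tilde v)\le\mathcal E(\bar v^P)+CL\eta_*$.

On $[\xi_j\pm L/10]$, adding $\kappa$ raises the mass density by at least $\frac12z^{N+2}m_{\bar v^P}$. Therefore
$$I(\tilde v)\le I(\bar v^P)-cz^N.$$
By confinement, the total added mass is $o_p(1)$. Adding $\kappa$ moves the finite window endpoints, viewed as levels, by $o_p(1)$. So $\tilde v$ is still an $o_p(1)$-family. Replace $\bar v^P$ by $\tilde v$, and place $P'$ with offset zero.

Now glue all the blocks in their new positions. By (5.5) and Lemma 4.3, we obtain a confined $o_p(1)$-family over an aligned configuration on which
$$I\le I(u)+Crz^{1.5N}-c\varepsilon(r-1)z^{1.2N}<I(u).$$
Lemma 4.2(c) provides $u'$. ∎

## 6. Proof of Theorem 1

Let $c_*=\inf_{\mathcal N}I\ge0$. By Lemma 4.2(c), there is a constant $\delta_1>0$ such that
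$$\text{every $\delta_1$-family over an aligned configuration meets }\mathcal N.\tag{6.1}$$

**A minimizer exists.** By Proposition 5.1, there is a minimizing sequence of confined $\delta_p$-towers. Normalize $x_1=0$. Along a subsequence the configurations converge, and by Helly's theorem the functions converge pointwise to some $u$.

Use Fatou's lemma for the energies and dominated convergence for the masses. Then $u$ is a $\delta_p$-tower, and Lemma 4.2(b) gives $I(T_\mu u)\le c_*$ for all $\mu$. By (6.1), the infimum is attained. By Proposition 5.1, every minimizer is a confined, balanced $\delta_p$-tower over an aligned configuration.

**A minimizer $u$ solves the equation.** Suppose $\langle I'(u),v\rangle<0$ for some $v\in\mathcal K$. For small $t>0$, $T_\mu u+tv$ is a $\delta_1$-family, and $I<c_*$ on it. Near $\mu=\mathbf 1$ this inequality follows from the sign of the derivative and $I(T_\mu u)\le c_*$. Elsewhere it follows from the gap in Lemma 4.2(b). This contradicts (6.1).

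So $\langle I'(u),v\rangle\ge0$ on $\mathcal K$, while $\langle I'(u),u\rangle=0$. Hence $u$ minimizes the convex functional
$$v\mapsto(1+\beta)\mathcal E(v)-\langle M'(u),v\rangle$$
over $\mathcal K$. Replacing $v\in\mathcal D$ by its symmetric decreasing rearrangement does not increase this functional, by [AL] and the Hardy–Littlewood inequality. Thus $u$ minimizes it over $\mathcal D$, and $I'(u)=0$.

A multiple $V$ of $u$, with a factor depending only on $(n,s,p)$, therefore solves the equation in (1.1). It is positive: otherwise it vanishes on an open set, and a nonnegative test function supported there gives a contradiction. Since $\mathcal E(u)=M(u)$, comparison of Sobolev quotients gives $\int V^q=M(u)\mathcal S^{n/\sigma}$. By (4.1), $|M(u)-k|\le k\delta_p$.

**Uniform boundedness.** Let $x_1=0$ and $\Phi(b)=M((u-b)_+)$. Testing the equation with $(u-b')_+$ gives
$$\Phi(b')^{1-z}\le M(u;\{u>b'\})\le\Big(\frac{b'}{b'-b}\Big)^q\Phi(b)\qquad(b'>b).$$
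With $b_i=(2-2^{-i})b$ we get $\Phi(b_{i+1})\le(2^{(i+2)q}\Phi(b_i))^{1+\beta}$. So $u\le2b$ once $\Phi(b)$ is below a threshold independent of $k$. Now $\{u>b\}\subset(-\infty,1-\varepsilon^{-1}\log b)$. By confinement, the threshold is reached for some $b$ independent of $k$ and of the pattern.

**Inequivalence.** We may assume $\delta_0<c_0/10$. For a $\delta_0$-tower over an aligned configuration, let $t_1,t_2,\dots$ be the least points with
$$M(u;(-\infty,t_1))=c_0/2,\qquad M(u;(t_j+NL/4,\,t_{j+1}))=c_0/2.$$
By (4.1), this procedure yields exactly $k$ points, and $|t_j-x_j|\le L/10$. So $N_j$ is the integer nearest to $(t_{j+1}-t_j)/L$. Thus $k$ and the pattern are determined by $u$, and they are invariant under dilations. Equivalent radially nonincreasing solutions differ only by a dilation. This proves (a).

**Infinite towers.** Fix a sequence in $\{N,N+1\}^{\mathbb N}$. Let $u^{(k)}$ be minimizers for its initial segments, with $x_1=0$. They are uniformly bounded. Testing with $\chi^pu^{(k)}$ for a cutoff function $\chi$ gives the usual Caccioppoli bound in $W^{s,p}_{\rm loc}(\mathbb R^n)$.

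Along a subsequence, $u^{(k)}\to u$ pointwise and each $x_j$ converges. The functions
$$|u^{(k)}(X)-u^{(k)}(Y)|^{p-2}\big(u^{(k)}(X)-u^{(k)}(Y)\big)$$
converge pointwise, and they are locally bounded in $L^{p/(p-1)}(|X-Y|^{-n-sp}dX\,dY)$. So they converge weakly on bounded sets. The tails converge by dominated convergence. Hence the same fixed multiple of $u$ solves (1.1) against test functions in $C_c^\infty$.

The mass conditions in (4.1) pass to the limit, so $u$ determines the sequence. We have $U\le2$. Every interval of length $2NL$ in $(0,\infty)$ contains a point where $U\ge1/2$. By monotonicity of $u$, it follows that $U\ge z^{2N}/2$ on $(0,\infty)$. Since $U=|X|^{(n-sp)/p}u$, this proves (b). ∎

## 7. Proof of Theorem 2

Choose a constant $\delta_2<\min(\delta_0,1/10)$ such that $T_\mu u$ is a $\delta_1$-family for every $\delta_2$-tower $u$. Enlarge $p_0$ so that the $o_p(1)$ errors below are less than $\delta_2$. Now fix $p\ge p_0$, $k$ and a pattern. In this section, constants may depend on these.

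On $\mathcal K_0=\{u\in\mathcal K:u=0\text{ for }x>0\}$ consider
$$I_\tau(u)=(1+\beta)\mathcal E(u)-\frac q{q-\tau}\int m_u^\tau,\qquad m^\tau_u=e^{\tau\varepsilon x}U^{q-\tau}.$$
Up to constant factors and a rescaling of $u$, this is the functional of (1.2). Towers satisfy $U\le2$, so $|m_u^\tau-e^{\tau\varepsilon x}m_u|\le C\tau\rho_u$. By Hardy's inequality,
$$I_\tau(u)=I(u)+\int(1-e^{\tau\varepsilon x})m_u+O(\tau),\tag{7.1}$$
and the integrand is nonnegative.

Let $\mathcal N_\tau$ be the set of $\delta_2$-towers in $\mathcal K_0$, over aligned configurations with $x_1\ge-\tau^{-1/2}$, such that $\langle I_\tau'(u),u_j\rangle=0$ for all $j$. For $\delta$-towers in $\mathcal K_0$ over such configurations, $\|m^\tau_u-m_u\|_1\le2\delta+C\sqrt\tau$. So for small $\tau$, the proofs of Lemma 4.2(b),(c) apply to $I_\tau$, with $m_u^\tau$ in place of $m_u$.

**Upper bound.** Translate a minimizer $u^*$ from Section 6 so that $x_k=-\tau^{-1/4}$. Then $(T_\mu u^*-2)_+$ is an $o_p(1)$-family in $\mathcal K_0$. Subtracting $2$ does not raise the energy. By confinement, it loses mass at most $C\exp(-c\tau^{-1/4})$. Hence (7.1) gives
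$$c_\tau:=\inf_{\mathcal N_\tau}I_\tau\le c_*+C\tau^{3/4}.$$

**Almost minimizers satisfy the constraints with room to spare.** Let $u\in\mathcal N_\tau$ with $I_\tau(u)\le c_\tau+\tau$. Then
$$I(T_\mu u)+\int(1-e^{\tau\varepsilon x})m_{T_\mu u}\le c_*+C\tau^{3/4}-c|\mu-\mathbf 1|^2.\tag{7.2}$$
By (6.1), $I(T_\mu u)\ge c_*$ for some $\mu$. It follows that $x_1\ge-C\tau^{-1/4}$.

We claim that, for small $\tau$, every such $u$ is a $2\delta_p$-tower over some aligned configuration $\mathbf x'$. Take a sequence with $\tau\to0$ and translate so that $x_1=0$. Along a subsequence the configurations converge, and $u$ converges pointwise to a $\delta_2$-tower $u^\infty$. The Brezis–Lieb lemma [BL] gives
$$I(T_\mu u)-I(T_\mu u^\infty)-I(T_\mu u-T_\mu u^\infty)\to0.$$
Mass can escape only through the two unbounded ends, so eventually $M(T_\mu u-T_\mu u^\infty)\le1$. By the Sobolev inequality, $I\ge\beta\mathcal E$ on this difference.

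Choose $\mu$ with $T_\mu u^\infty\in\mathcal N$. Then (7.2) forces $\mu=\mathbf 1$, $I(u^\infty)=c_*$, and $u\to u^\infty$ in $\mathcal D$. As a minimizer, $u^\infty$ is a $\delta_p$-tower over an aligned configuration. This proves the claim. The points $t_j$ of Section 6 show that $|x'_j-x_j|\le L/5$.

**Conclusion.** Fix a small $\tau$ and take a minimizing sequence in $\mathcal N_\tau$. Pass to a pointwise limit $u$, with both $\mathbf x$ and $\mathbf x'$ converging. Since $m^\tau\le2^qe^{\tau\varepsilon x}$ on $(-\infty,0]$, the nonlinear terms converge. Hence
$$I_\tau(T_\mu u)\le c_\tau-c|\mu-\mathbf 1|^2.$$
By the remark after Lemma 4.1, $T_\mu u$ is an $o_p(1)$-family over $\mathbf x'$. So it meets $\mathcal N_\tau$, necessarily at $\mu=\mathbf 1$. Thus $u$ is a minimizer.

For $v\in\mathcal K_0$ and small $t>0$, the family $T_\mu u+tv$ also meets $\mathcal N_\tau$. As in Section 6, this gives $\langle I_\tau'(u),v\rangle\ge0$ on $\mathcal K_0$. Rearrangement preserves the condition of vanishing outside $B_1$, so a fixed multiple of $u$ solves (1.2).

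This solution determines $k$ and the pattern, as before. Any prescribed finite number of patterns is therefore realized by distinct solutions once $\tau$ is small. ∎
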